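\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\theenumi}{\roman{enumi}}

\title{Hammer's X-ray problem for three point sources}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The X-ray of a planar convex body at a point records the length of its chord on every line through that point. Hammer asked in 1961 how many X-rays are needed to determine a convex body, and Vol\v ci\v c proved in 1986 that four points in general position suffice. We show that three points never do: given any three points of the plane, there are two distinct convex bodies with the same X-rays at all three. The answer to Hammer's question for these X-rays is therefore four. The two bodies differ by finitely many small lunes. We first find the positions of the lunes and invert the linearized equations near their corners. We then solve the exact equations by the compensation approach, which was used by Hoang, Raschel and Tarrago to construct harmonic functions of singular random walks.
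\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Point X-rays of convex bodies}
Let $K\subset\R^2$ be a convex body, i.e., a compact convex set with non-empty interior. Its X-ray at a point $p$, called the source, is the function
\[
X_pK(D)=\operatorname{length}(K\cap D),\qquad D\text{ a line through }p.
\]
A set of sources \emph{determines convex bodies} if any two convex bodies with the same X-rays at all these sources are equal. Hammer \cite{Ha} asked how many sources are required. Vol\v ci\v c \cite{Vo} proved that any four points, no three of them collinear, determine convex bodies.

Can three points be enough? For non-collinear points, this is one of the open problems of \cite[Ch.~5]{Ga}; see also \cite[A2]{CFG}. To our knowledge it has remained unanswered.

\begin{thm}\label{thm:main}
For any distinct points $p_1,p_2,p_3\in\R^2$, there exist convex bodies $K^+\neq K^-$ such that $X_{p_i}K^+=X_{p_i}K^-$ for $i=1,2,3$. Both bodies lie in the same open half-plane bounded by the line $p_1p_2$. If the three points are not collinear, then $p_3$ is interior to both bodies.
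\end{thm}

Together with Vol\v ci\v c's theorem, this gives:

\begin{cor}
The least number of point sources that determine convex bodies is four.
\end{cor}

Theorem~\ref{thm:main} also shows that two sources, or three collinear ones, do not suffice even for directed X-rays, in which lines are replaced by rays.

\subsection*{Outline of the construction (Part~\ref{part:1})}
The symmetric difference of $K^+$ and $K^-$ will consist of twelve small lunes, or eight in the collinear case. Seen from any source, the lunes line up in pairs, and the two lunes of a pair must have the same X-ray. We find positions for which these equations have an exact solution in the limit of infinitely small lunes. Near a corner of the lunes, the linearized equations involve only dilations. We show that they have a right inverse, up to finitely many obstructions and a finite loss of derivatives.

\subsection*{Outline of the construction (Part~\ref{part:2})}
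For lunes of positive size, the limit solution has a small error. We push this error along the lunes, from one corner to the other. Near the second corner we repeatedly reduce it by means of the right inverse. All the obstructions but one are controlled by conservation laws, and the last one is removed by adjusting a real parameter.

\subsection*{Compensation approach}
This method is due to Adan, Wessels and Zijm \cite{AWZ}. Our starting point is its use by Hoang, Raschel and Tarrago \cite{HRT}. They cancel the error on one boundary condition by a term which creates an error on the other, and so on. Their series converges because the successive terms run along a curve into its double point.

Here the conditions are the three X-rays, and the corners of the lunes play the role of the double point. Moving a boundary point cancels the error on one line and creates errors on two other lines. The compensations thus form a tree, and we must order them so that all new errors lie ahead of the old ones (Lemma~\ref{lem:order}). The resulting series converges at the corner that the errors leave. At the corner that they approach, it has to be stabilized.

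\subsection*{Related literature on Hammer's problem}
For parallel X-rays, the problem was solved by Gardner and McMullen \cite{GM}. Falconer \cite{Fa} and Gardner \cite{Ga83} obtained uniqueness results for two sources whose line meets the body. Vol\v ci\v c \cite{Vo} also proved uniqueness for three non-collinear sources outside the body; see \cite[Sec.~5.3]{Ga} for an account of these results.

Several of our ingredients have earlier sources. The conservation laws of Lemma~\ref{lem:cons} use the measures of \cite{Vo}. Polygons whose vertices line up in pairs were studied in \cite{DGP} for X-rays of finite sets. Lemma~\ref{lem:order} is a statement of tropical linear independence, in the spirit of \cite{AGG}, and the set $\cV$ of the appendix is akin to the slope varieties of \cite{Ma}. The iteration in Lemma~\ref{lem:stage} combines Nash--Moser smoothing \cite{Mo} with the alternation of controlled and free phases of \cite{LR}. The proof relies on theorems of Ax and of H\"ormander, and on two properties of subanalytic sets, which are stated where they are used.

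\subsection*{Further questions}
\begin{itemize}
\item Our bodies have corners. Can they be chosen smooth, or analytic?
\item Which sets of four collinear points determine the convex bodies that miss their line?
\end{itemize}

\part{Lunes and the linearized equations}\label{part:1}

\section{Reduction to a system of lunes}

\subsection{A projective change of coordinates}
Let $\sigma(x,y)=1+\omega(mx+ny)$, with $\omega mn\neq0$. On the half-plane $\{\sigma>0\}$, the projective map $\Phi(z)=z/\sigma(z)$ preserves convexity. Along any line, it multiplies the length element by a constant times $\sigma^{-2}$. We call $\int\sigma^{-2}|dz|$ the \emph{weighted length}. We consider three pencils of lines: the horizontal lines, the vertical lines, and
\begin{itemize}
\item[(N)] the lines through the origin, with $(m,n)=(1,-1)$; or
\item[(C)] the lines $x+y=\text{const}$, with $m\neq n$.
\end{itemize}
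Their images under $\Phi$ pass through $p_1=(\frac1{\omega m},0)$, $p_2=(0,\frac1{\omega n})$ and $p_3$. Here $p_3=0$ in case (N), and $p_3=\frac{mp_1-np_2}{m-n}$ in case (C).

Equality of X-rays is preserved by affine maps, and every triple of distinct points is an affine image of one of these triples, whatever the value of $\omega\ne0$. So it is enough to find, for one value of $\omega\neq0$, two convex bodies in $\{\sigma>0\}$ whose chords on the lines of the three pencils have equal weighted lengths.

\subsection{Construction of the configurations}
Let $\Gamma$ be the graph of the hexagonal prism in case (N), and of the cube in case (C). It is planar, cubic and bipartite. We write $g$ for its vertices, $\sgn(g)=\pm1$ for the bipartition, $e$ for its edges, and $N\in\{18,12\}$ for the number of edges.

\begin{lem}\label{lem:seed}
There exist $\omega\neq0$, a convex polygon in $\{\sigma>0\}$ with vertices $z_g$ and with the origin in its interior, real $2\times2$ matrices $J_g$, and an assignment of a pencil to each edge, all three pencils occurring at each vertex, such that:
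\begin{enumerate}
\item\label{it:C} The ends of each edge lie on one line of its pencil. The configuration $(z_g)$ belongs to an analytic manifold $\cC$, of dimension $N/3+1$, of configurations with this property. For every $v\in\R^2$, the vector $(J_gv)_g$ is tangent to $\cC$.
\item\label{it:supp} The line through $z_g$ directed by the first column of $J_g$ meets the polygon only at $z_g$. The second column points to the side of this line away from the polygon.
\item\label{it:det} $|\det J_g|=\sigma(z_g)^2$. In case (N), the ends of a radial edge are opposite points.
\item\label{it:a} Let $u_e$ be the coordinate of the pencil of $e$, namely $y$, $x$, the polar angle modulo $\pi$, or $x+y$. The form $du_e\circ J_g$ is the same at both ends of $e$. It is a non-zero multiple of $ds+a_e\,dt$, and the numbers $a_e$ are pairwise distinct.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Case (N).} Let $\alpha_1=1$, $\alpha_2=2$, and let $\alpha_3$ be close to $-3$. The vertices are $\pm z_{ij}$, where $z_{ij}=(\alpha_i,\alpha_j)$ and $i\ne j$. The manifold $\cC$ consists of the nearby configurations $(x_i,y_j)$, $-b(x_i,y_j)$, and has seven parameters.

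Let $\epsilon\ne0$ be small. For each cyclic permutation $(i,j,k)$ of $(1,2,3)$, put $\iota_{ij}=-\iota_{ji}=1$ and $q_k=\epsilon(1/\alpha_j-1/\alpha_i)$. Set
\[
\xi_i=\alpha_i(1+q_i),\qquad \upsilon_j=\alpha_j(1-q_j),\qquad c_{ij}=\frac{\sigma(z_{ij})^2}{\xi_i\upsilon_j}.
\]
The six equations $X_i-Y_j=\iota_{ij}c_{ij}$ are solvable if and only if $\sum c_{ij}=0$. At $\epsilon=\omega=0$, this sum equals $2(\alpha_1+\alpha_2+\alpha_3)/(\alpha_1\alpha_2\alpha_3)$. We may thus choose $\alpha_3$ by the implicit function theorem. We normalize $X_1=\frac5{14}$.

Put $v=(\xi_i,\upsilon_j)$, $T=(\xi_iX_i,\upsilon_jY_j)$ and $\mu=-4\omega/\epsilon$. Let $J$ have columns $T,v$ at $z_{ij}$, and columns $-T-\mu z_{ij},-v$ at $-z_{ij}$. Since $q_1+q_2+q_3=0$, we have
\[
\det(T,v)=\iota_{ij}\sigma(z_{ij})^2,\qquad \det(z_{ij},v)=\epsilon\iota_{ij}(\alpha_i-\alpha_j).
\]
Hence $\det(T+\mu z_{ij},v)=\iota_{ij}\sigma(-z_{ij})^2$. This proves (\ref{it:det}), while (\ref{it:C}) and the first claim of (\ref{it:a}) follow from the definitions.

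At $\epsilon=\omega=0$ we find $X=Y=(\frac5{14},-\frac17,\frac1{42})$. The twelve points are then distinct points of the ellipse $x^2+xy+y^2=7$, the vector $T$ is tangent to it, and $v=z_{ij}$. So (\ref{it:supp}) holds when $\epsilon$ and $\mu$ are small.

The numbers $1/a_e$ are
\[
X_i,\quad Y_j,\quad X_i+\frac{\mu}{1+q_i},\quad Y_j+\frac\mu{1-q_j},\quad
\frac{\det(z_{ij},T)}{\det(z_{ij},v)}=\frac{-1+o(1)}{\epsilon(\alpha_i-\alpha_j)}.
\]
The last six are large and distinct, since $\alpha_i-\alpha_j$ is close to $\pm1,\pm4,\pm5$. At $\omega=0$, the sum $\sum c_{ij}$ is even in $\epsilon$, so $\alpha_3=-3+O(\epsilon^2)$. From $X_1-Y_1=c_{12}+c_{32}+c_{31}$ and its cyclic analogues, we then get
\[
X-Y=\epsilon\bigl(\tfrac89,\tfrac{23}{18},-\tfrac23\bigr)+O(\epsilon^2).
\]
Choosing first $\epsilon$ and then $\omega$ small and non-zero makes all eighteen numbers distinct.

\emph{Case (C).} For $i,j\in\{\pm1\}$, the vertices are $z_{ij}=(2i,j)$ and $\tilde z_{ij}=(j+c,2i-c)$. The manifold $\cC$ consists of the nearby configurations $(x_i,y_j)$, $(y_j+b,x_i-b)$. Choose $c=O(\omega)$ with $(1+\omega c(m-n))^2=1+3\omega^2(m^2-n^2)$. Expanding the squares gives
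\[
ij\bigl(\sigma(z_{ij})^2-\sigma(\tilde z_{ij})^2\bigr)=\mu(Ai+Bj),
\]
where $\mu=2\omega(m-n)$, $A=-1+O(\omega^2)$ and $B=2+O(\omega^2)$.

Set $\xi_i=Ai+\kappa$ and $\upsilon_j=Bj-\kappa$. The four equations $X_i-Y_j=ij\,\sigma(z_{ij})^2/(\xi_i\upsilon_j)$ are solvable if and only if $\sum\sigma(z_{ij})^2(\kappa-Ai)(\kappa+Bj)=0$. This has a solution $\kappa=2\omega\kappa_0+O(\omega^2)$, where $\kappa_0$ is one of the two simple real roots of
\[
\kappa_0^2+2(m+n)\kappa_0+2mn=0.
\]
We normalize $X_1+X_{-1}=-\frac45$. Let $J$ have columns $(\xi_i,\upsilon_j)$, $(\xi_iX_i,\upsilon_jY_j)$ at $z_{ij}$, and columns $(\upsilon_j,\xi_i)$, $(\upsilon_jY_j+\mu,\xi_iX_i-\mu)$ at $\tilde z_{ij}$. The determinants are $-ij\,\sigma(z_{ij})^2$ and $ij\,\sigma(\tilde z_{ij})^2$. At $\omega=0$ the points lie on a circle, the first column is tangent to it, and the second is $z_g/5$.

It remains to compare the $a_e$. Put $P=2m+\kappa_0$ and $P'=2n+\kappa_0$. Up to $O(\omega^2)$, they are
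\begin{gather*}
-\tfrac25-i\omega P,\qquad -\tfrac25-i\omega P',\qquad \tfrac1{10}+\tfrac12j\omega P',\qquad \tfrac1{10}+\tfrac12j\omega P,\\
\frac{(2i+j)/5+\omega(2m+2n+\kappa_0)}{2j-i}.
\end{gather*}
They are distinct for small $\omega\neq0$, because $PP'=2mn$, $P-P'=2(m-n)$, $(P+P')^2=4(m^2+n^2)$ and $\kappa_0(2m+2n+\kappa_0)=-2mn$ are all non-zero.
\end{proof}

Fix a square face of $\Gamma$, with edges $e_1,\dots,e_4$ in cyclic order, and let $e_j'$ be the third edge at the common vertex of $e_{j-1}$ and $e_j$. We may assume that
\begin{equation}\label{eq:generic}
\text{the $a_e$ are $\Q$-linearly independent},\qquad
\gamma:=\sum_{j=1}^4a_{e'_j}(a_{e_j}-a_{e_{j-1}})\neq0.
\end{equation}
Indeed, Lemma~\ref{lem:seed} persists if, in every $J_g$, we add the same small multiple of one column to the other. One such operation makes all the $a_e$ non-zero. The other replaces $a_e$ by $a_e/(1+ca_e)$. These functions of $c$ have distinct poles, so \eqref{eq:generic} holds for all but countably many $c$.

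\subsection{The equations}
We use two small parameters: $\eta>0$ for the slopes of the lunes, and $\delta>0$ for their size. The parameter $\delta$ will be chosen last.

Near $z_g$, write $z=z_g+\delta J_g(s,t)$. For $e\ni g$, let $U_{g,e}$ be a constant multiple of $u_e(z)-u_e(z_g)$. Let $R_{g,e}$ be a constant multiple of the weighted length from $\{t=0\}$ to $z$, measured along the line of the pencil and given the sign of $t$. We choose the constants so that
\begin{equation}\label{eq:UR}
(U_{g,e},R_{g,e})=\delta^{-1}\Psi_{g,e}(\delta s,\delta t)=(s+a_et,\,t)+O\bigl(\delta(s^2+t^2)\bigr),
\end{equation}
with $\Psi_{g,e}$ analytic. Formula \eqref{eq:UR} also makes sense at $\delta=0$.

The constants agree at the two ends of $e$. For $U$, this is Lemma~\ref{lem:seed}(\ref{it:a}). For $R$, it then follows from Lemma~\ref{lem:seed}(\ref{it:det}): the measure $\sigma^{-2}dx\,dy$ is the product of the weighted length with $|du_e|$, or with $|z|\,|du_e|$ for the radial pencil.

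A family $f=(f_{g,i})$, $i\in\{1,2\}$, is \emph{admissible} if:
\begin{itemize}
\item $f_{g,i}$ is concave and $3\eta$-Lipschitz on an interval $[0,s_g]$, with $|s_g-1|\le\frac14$;
\item $f_{g,1}<f_{g,2}$ on $(0,s_g)$, both functions vanish at $0$, and they agree at $s_g$;
\item the right endpoints of the graphs form a configuration in $\cC$.
\end{itemize}
We call the graphs \emph{arcs}, and denote by $L_g$ the lune between the two arcs at $g$. The map \eqref{eq:UR} sends the graph of $f_{g,i}$ to the graph of a function $T_{g,e}f_{g,i}$. Its domain is an interval which is the same at both ends of $e$. The \emph{error} of $f$ is $E(f)=(E_e)$, where
\[
E_e=\sum_{g\in e}\sgn(g)H_{g,e},\qquad H_{g,e}=T_{g,e}f_{g,2}-T_{g,e}f_{g,1}.
\]

\begin{lem}\label{lem:bodies}
If $\eta,\delta$ are small and some admissible family has error zero, then Theorem~\ref{thm:main} holds.
\end{lem}

\begin{proof}
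Choose one of the two arcs at each $g$, and join consecutive arcs by segments. These segments are nearly parallel to the sides of the polygon. By concavity and Lemma~\ref{lem:seed}(\ref{it:supp}), the closed curve obtained always turns in the same direction, and bounds a convex body.

Let $K^\pm$ be the body that uses $f_{g,2}$ exactly when $\sgn(g)=\pm1$. Then $K^\pm$ is the union of a common body and of the lunes of sign $\pm1$. Up to a factor depending only on $e$, the function $H_{g,e}$ gives the weighted lengths of the chords of $L_g$ in the pencil of $e$. So $E=0$ implies that $K^+$ and $K^-$ have equal weighted chord lengths in the three pencils. It remains to apply $\Phi$.
\end{proof}

Our model family is
\[
f^*_{g,i}=i\eta h,\qquad h(s)=s-s^{3/2},\qquad 0\le s\le1.
\]
At $\delta=0$ its error is zero, because $T_{g,e}$ then does not depend on $g$.

\subsection{Conservation laws}
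Let $\cZ$ be the space of vectors $\psi=(\psi_e)$ such that $\sum_{e\ni g}\psi_e=0$ for all $g$. If the edges are oriented by the bipartition, this is the cycle space of $\Gamma$.

\begin{lem}\label{lem:cons}
There is a non-zero $\psi^+\in\cZ$ with $(a_e\psi_e^+)\in\cZ$ and with the following property. If the error of an admissible family is supported in $[0,\rho]$, then for all $\psi\in\cZ$,
\[
\Bigl|\sum_e\psi_e\int E_e\,du\Bigr|\le C|\psi|\rho\|E\|_{L^1},\qquad
\Bigl|\sum_e\psi^+_e\int uE_e\,du\Bigr|\le C\rho^2\|E\|_{L^1},
\]
where $C$ does not depend on $\delta$.
\end{lem}

\begin{proof}
Let $d\nu=\delta^{-2}\sigma^{-2}dx\,dy$. In case (C), we have $U_{g,e}=s+a_et$ and $d\nu=dU\,dR$ exactly. The relation between the three forms $dx$, $dy$, $d(x+y)$ yields $\psi^+$. The identities $\sum_{e\ni g}\psi_e=0$ and $\sum_{e\ni g}\psi_e^+U_{g,e}=0$, integrated over $L_g$ and summed with the signs $\sgn(g)$, show that both left-hand sides vanish.

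In case (N), the edges of a face $F$ alternate between two pencils. Set $y_F=1$ for the two hexagons. Set $y_F=|\alpha_i/x|$ for the square whose vertices have $x=\pm\alpha_i$, and $y_F=|\alpha_j/y|$ for the square whose vertices have $y=\pm\alpha_j$. Integrating in Cartesian or polar coordinates gives, for $g\in e\subset F$,
\[
\int_{L_g}y_F\,d\nu=\int k_{F,e}(\delta u)H_{g,e}(u)\,du.
\]
Here $k_{F,e}$ is analytic, is the same at both ends of $e$, and $k_{F,e}(0)=1$. If $F,F'$ are the two faces containing $e$, then $k_{F,e}/k_{F',e}=y_F/y_{F'}$ on the corresponding line.

Order the three pencils cyclically. Put $o(F,e)=1$ if the other pencil of $F$ follows that of $e$, and $o(F,e)=-1$ otherwise. These signs alternate around $F$, so
\begin{equation}\label{eq:face}
\sum_{e\subset F}o(F,e)\int k_{F,e}(\delta u)E_e(u)\,du=0.
\end{equation}
The vectors $o(F,\cdot)$ are the face boundaries up to sign, and they span $\cZ$. This gives the first bound.

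Moreover $o(F',e)=-o(F,e)$, so we may define $\psi^+$ by
\[
\sum_{F\supset e}o(F,e)k_{F,e}(\delta u)=\delta\psi_e^+u+O(\delta^2u^2).
\]
Then $\psi_e^+(ds+a_edt)=\sum_{F\supset e}o(F,e)\,dy_F\circ J_g$. This form is non-zero, and its sum over $e\ni g$ vanishes. Summing \eqref{eq:face} over $F$ and dividing by $\delta$ gives the second bound.
\end{proof}

\section{The linearized equations at a corner}

\subsection{The symbol}
At $s=0$, the arcs of $f^*$ are tangent to the lines $t=i\eta s$. For $\delta=0$, the linearization of $E$ at these lines is
\[
(\cM\varphi)_e(u)=\sum_{g\in e}\sum_{i=1}^2\frac{(-1)^i\sgn(g)}{r_{e,i}}\,\varphi_{g,i}\Bigl(\frac u{r_{e,i}}\Bigr),\qquad r_{e,i}=1+i\eta a_e.
\]
Under the Mellin transform $\widehat\varphi(\zeta)=\int_0^\infty\varphi(s)s^\zeta ds$, the operator $\cM$ becomes multiplication by an $N\times\frac{4N}3$ matrix $M(\zeta)$. Its entry in row $e$ and column $(g,i)$ is $(-1)^i\sgn(g)r_{e,i}^\zeta$ if $g\in e$, and zero otherwise. For a constant vector $c$, we have $\cM(cs^j)=M(-j-1)c\,u^j$.

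\begin{prop}\label{prop:symbol}
For almost every real $\eta$ near $0$, the following hold.
\begin{enumerate}
\item\label{it:rank} $M(\zeta)$ has rank $N$ for all complex $\zeta\notin\{0,1,-1\}$.
\item\label{it:simple} The left kernels at $0$, $1$ and $-1$ are spanned by $\cZ$, by $\psi^+$ and by $\psi^-=(\psi_e^+r_{e,1}r_{e,2})$, respectively. At each of these points $\zeta_0$, there is no holomorphic row vector $\psi$ with $\psi(\zeta_0)\ne0$ and $\psi M=O((\zeta-\zeta_0)^2)$.
\item\label{it:dio} There are $c,C>0$ such that, for every $|\zeta|\ge2$, some $N\times N$ minor of $M(\zeta)$ has modulus at least $c|\zeta|^{-C}e^{-C|\Re\zeta|}$.
\end{enumerate}
\end{prop}

The proof is given in Appendix~\ref{app}. We take $\eta>0$ such that the proposition holds for both $\eta$ and $-\eta/2$, and small enough for Section~\ref{sec:step}.

\subsection{A right inverse}
We use the norms
\[
\|\varphi\|_j=\max_{l\le j}\,\sup_s\bigl|(s\partial_s)^l(\varphi/s)\bigr|.
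\]
These norms and the operator $\cM$ are invariant under the dilations $\varphi\mapsto\varphi(\rho\,\cdot)/\rho$. The \emph{moments} of a function $Y=(Y_e)$ at scale $\rho$ are the numbers $\rho^{-2-\zeta}\psi\widehat Y(\zeta)$, where $\zeta\in\{0,\pm1\}$ and $\psi$ runs through a fixed basis of the left kernel of $M(\zeta)$.

\begin{prop}\label{prop:inverse}
There are constants $\Lambda\geq16$ and $d\in\mathbb N$ with the following property. For each $\rho>0$, there is a linear map $\cR$, from smooth functions supported in $[\rho/16,2\rho]$ to smooth functions supported in $[\rho/\Lambda,\Lambda\rho]$, such that
\[
\|\cR Y\|_j\le C_j\|Y\|_{j+d},\qquad \|Y-\cM\cR Y\|_0\le C\sum|\text{moments of }Y|.
\]
The constants do not depend on $\rho$.
\end{prop}

\begin{proof}
By dilation we may take $\rho=1$. Consider the ring of entire functions that are bounded by $C(1+|\zeta|)^Ce^{C|\Re\zeta|}$ for some $C$. By the Paley--Wiener--Schwartz theorem, these are the Mellin transforms of the distributions with compact support in $(0,\infty)$. H\"ormander's theorem \cite{Ho} states that $F_1,\dots,F_r$ generate the unit ideal of this ring if $\sum|F_j|\ge c(1+|\zeta|)^{-C}e^{-C|\Re\zeta|}$ for some $c,C>0$.

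Let $P$ be the polynomial whose zeros, with multiplicities, are the common zeros of the maximal minors of $M$. By Proposition~\ref{prop:symbol}, H\"ormander's theorem applies to the minors divided by $P$. Cramer's rule then gives a matrix $B$ over the ring with $MB=P\cdot\mathrm{Id}$.

Subtract from $Y$ a combination of fixed test functions, with the moments as coefficients, to obtain $Y'$ with zero moments. By Proposition~\ref{prop:symbol}(\ref{it:simple}), the elementary divisors of $M$ at each $\zeta_0\in\{0,\pm1\}$ are $1$ or $\zeta-\zeta_0$. So near $\zeta_0$, the vector $\widehat{Y'}$ is $M$ times a holomorphic vector.

Choose $\varphi$, linearly in $Y'$ and in a fixed finite-dimensional space of test functions, so that $\widehat\varphi$ matches these three holomorphic vectors to order $\deg P$. Then $(\widehat{Y'}-M\widehat\varphi)/P$ is entire. It is the transform of a smooth function $Y''$, obtained by finitely many integrations, with support in a fixed compact set. Define $\cR Y$ as the real part of the function with transform $\widehat\varphi+B\widehat{Y''}$. Multiplication by $B$ is convolution with a compactly supported distribution of finite order, which gives the bounds.
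\end{proof}

\part{Constructing the lunes via the compensation approach}\label{part:2}

\section{The compensation step}\label{sec:step}

\subsection{Ordering the compensations}
Each equation $E_e=0$ involves four arcs. The next lemma selects the one that will be used to cancel $E_e$.

\begin{lem}\label{lem:order}
There are real numbers $d_e$ such that, for every edge $e$, some pair $(g,i)$ with $g\in e$ and $i\in\{1,2\}$ satisfies
\begin{equation}\label{eq:order}
d_e-ia_e<d_{e'}-ia_{e'}\qquad\text{for both other edges }e'\ni g.
\end{equation}
\end{lem}

\begin{proof}
Define the monotone map
\[
F(d)_e=\max_{g\in e,\;i}\ \min_{e'\ni g,\;e'\ne e}(d_{e'}-ia_{e'}+ia_e).
\]
We want $d<F(d)$ in every coordinate. Given $\epsilon>0$, iterate $d\mapsto\max(d,F(d)-\epsilon)$, starting from $0$. If all the coordinates become positive, then each has been raised at some step, so that $d\le F(d)-\epsilon$ by monotonicity.

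Suppose this happens for no $\epsilon$. Taking the limit of the iteration, and then a limit point as $\epsilon\to0$, gives $d\in[0,\infty]^N$ with $d\geq F(d)$ and with a zero coordinate. Let $Z$ be the subgraph formed by the edges with $d_e<\infty$. Say it has $l$ edges and $v$ vertices, so that $v\ge2l/3$. For each $i$, the inequality $d\ge F(d)$ says that no sublevel set of $d-ia$ on $Z$ has a vertex of degree one.

Pass from one sublevel set to the next. Either the number of edges minus the number of vertices increases, or the new edges form new disjoint cycles, with at least four new vertices. Hence $d-ia$ takes at most $l-v+v/4\le l/2$ values on $Z$. Now $a=(d-a)-(d-2a)$, so the $l$ numbers $a_e$, $e\in Z$, span a $\Q$-vector space of dimension at most $l-1$. This contradicts \eqref{eq:generic}.
\end{proof}

We assign to each edge an arc $(g,i)$ satisfying \eqref{eq:order}. Distinct edges receive distinct arcs.

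We measure position along the lunes by $\theta(s)=2\log(s^{-1/2}-1)$. Then $\theta'=-1/h$, and $\theta$ runs from $-\infty$ at $s=1$ to $+\infty$ at $s=0$. Define the \emph{phase} of the line $\{U_{g,e}=u\}$ to be $\theta(u)+\eta d_e$. For $\delta=0$, the line of $e$ through the point $(s,f^*_{g,i}(s))$ has phase
\[
\theta(s)+\eta(d_e-ia_e)+O(\eta^2).
\]
For small $\eta$, we can therefore fix $\ell\in(0,\eta)$ with the following property. \emph{At any point of the arc assigned to $e$, the lines of the two other edges have phases exceeding that of the line of $e$ by at least $4\ell$.} Choosing $\ell$ with some margin, this remains true when the arcs and the functions $U_{g,e}$ are perturbed by small multiples of $h$.

Fix a smooth $\chi$ with values in $[0,1]$, equal to $1$ on $[0,\ell]$ and supported in $[-\ell,2\ell]$. The \emph{compensation step at $x$} changes the arc $f_{g,i}$ assigned to each $e$ by
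\begin{equation}\label{eq:step}
T_{g,e}f_{g,i}^{\rm new}=T_{g,e}f_{g,i}-(-1)^i\sgn(g)\,\chi(\text{phase}-x)\,E_e.
\end{equation}
The points that move affect the other equations only at phases $\ge x+3\ell$. Below this phase, the new error is exactly $(1-\chi)E$. Consequently, the steps at $x,x+\ell,\dots,x+(j-1)\ell$ make the error vanish for all phases in $[x,x+j\ell]$. If the error was zero at earlier phases, it remains so. We take $\eta$ so small that a step involves only the parts of the arcs where $|\theta-x|<1/20$. From now on $\eta$ is fixed.

\subsection{Estimates for one step}
Take a reference family $f^0$ and write an arc as $f^0+hw$. Its image under $T_{g,e}$ has the form $T_{g,e}f^0+h\,Gw$. As a function of $\theta$, the graph of $Gw$ is the image of the graph of $w$ under a map
\[
(\theta,w)\mapsto\bigl(\theta+G_1(\theta,w),\,wG_2(\theta,w)\bigr).
\]
Near $s=0$ we may equally use $s$ and $-\log s$ in place of $h$ and $\theta$.

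In our applications, the maps \eqref{eq:UR} are smooth and fix the corner under consideration, and $f^0/h$ is a smooth function of $\sqrt s$. Hence all the derivatives of $G_1$ and $G_2$ are bounded, uniformly in $\delta$. Moreover, $\partial_\theta G_1$ and $G_2-1$ are small.

\begin{lem}\label{lem:graph}
Let $k\ge1$. If $w$ and $\tilde w$ are small in $C^1$, then
\[
|Gw-G\tilde w|_{C^0}\le C|w-\tilde w|_{C^0},\qquad |Gw|_{C^k}\le C_k|w|_{C^k}.
\]
One may take $C_k=3$ if $|w|_{C^1}$ is small enough and $G_1(\cdot,0)$, $G_2(\cdot,0)$ are close enough to constants in $C^k$, the thresholds depending on $k$. These estimates are local in $\theta$, and they also hold for $G^{-1}$.
\end{lem}

\begin{proof}
The first bound holds because the graphs are uniformly Lipschitz. The part of $Gw$ that is linear in $w$ is
\[
\bigl(G_2(\cdot,0)\,w\bigr)\circ\bigl(\mathrm{id}+G_1(\cdot,0)\bigr)^{-1}.
\]
Under the last hypothesis, its $C^k$ norm is at most $2|w|_{C^k}$. By the chain rule, the derivatives of the remainder up to order $k$ are sums of products $w^{(j_1)}\cdots w^{(j_r)}$ with bounded coefficients, where $r\ge2$ and $\sum(j_i-1)_+\le k-1$. By interpolation, these products are $O(|w|_{C^1}|w|_{C^k})$. The inverse map has the same form.
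\end{proof}

With this notation, a step reads
\begin{equation}\label{eq:stepG}
w^{\rm new}=G^{-1}(Gw\pm\chi E_e/h),\qquad E_e/h=E_e(f^0)/h+\sum\pm Gw,
\end{equation}
where the sum is over the four arcs of $e$.

\section{Behavior at the two corners}

\subsection{Reducing the error near \texorpdfstring{$s=0$}{s=0}}
Here the norms $\|\cdot\|_j$ are taken over $(0,4\Lambda\rho]$, where $\rho$ is the current scale. By \eqref{eq:UR}, we have $\|E(f^*)\|_j\le C_j\rho$.

We also need to compare $E$ with $\cM$. The derivative of $T_{g,e}$ at $f$ sends $\Delta$ to $\Delta(s(u))\,(\partial_tR-(T_{g,e}f)'\,\partial_tU)$, where $s(u)$ is the abscissa at which the line meets the arc. Both $s(u)/u$ and the last factor equal $1/r_{e,i}+O(\rho^{1/2}+\|f-f^*\|_1)$. Integrating from $f$ to $f+\Delta$, we get
\begin{equation}\label{eq:lin}
\|E(f+\Delta)-E(f)-\cM\Delta\|_0\le C\rho^{1/2}\|\Delta\|_1
\end{equation}
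whenever $\|f-f^*\|_1$ and $\|\Delta\|_1$ are at most $\rho^{1/2}$.

Given constants $A$ and $k$, we say that an admissible family $f$ is \emph{prepared at scale $\rho$} if
\begin{gather*}
f=f^*\text{ on }[0,\rho/4],\qquad E(f)=0\text{ for }u\ge\rho,\\
\|f-f^*\|_0\le\rho^{3/4},\qquad\|f-f^*\|_k\le\rho^{-A}.
\end{gather*}
The only obstruction not controlled by Lemma~\ref{lem:cons} is
\[
Q(f)=\sum_e\psi_e^-\int E_e(u)\,\frac{du}u.
\]

\begin{lem}\label{lem:stage}
There are $A$, $k$ and $\beta>0$ such that the following holds for all small $\rho$, uniformly in small $\delta$. If $f$ is prepared at scale $\rho$ and $|Q(f)|\le\rho^{15/8}$, then there is a family $\tilde f$, prepared at scale $\rho^{1+\beta}$, such that $\tilde f=f$ for $s\ge4\Lambda\rho$ and
\[
|Q(\tilde f)-Q(f)|\le C\rho^{17/8}.
\]
The map $f\mapsto\tilde f$ is continuous for the uniform norm on $[0,\frac12]$.
\end{lem}

\begin{proof}
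\emph{Choice of the constants.} Apply Lemma~\ref{lem:graph} to \eqref{eq:stepG} with $f^0=f^*$, and use the interpolation inequality $\|\chi E\|_k\le2\|E\|_k+C_k\|E\|_0$. We obtain a constant $C_0\ge2$, \emph{independent of $k$}, such that one compensation step
\begin{itemize}
\item changes $f$ by at most $C_0\|E\|_0$ in the norm $\|\cdot\|_0$;
\item multiplies each of $\|E\|_0$ and $\max(1,\|f-f^*\|_k)$ by at most $C_0$.
\end{itemize}
This holds as long as $\rho$ and $\|f-f^*\|_1$ are below a threshold that depends on $k$. Put
\[
B=\frac{\log C_0}\ell,\qquad\beta=\frac1{16(B+1)},\qquad A=\frac2\beta,\qquad c=\frac{A+1}k.
\]
We take $k$ so large that $c(d+2)\le\frac1{32}$ and $\frac{2(A+3)}k<\frac3{32}$. The constants $C$ below may depend on $k$.

\emph{First phase: we reduce the error.} We have $\|E\|_0\le C\rho^{3/4}$ and $\|E\|_k\le C\rho^{-A}$, and $E=E(f^*)$ for $u\le\rho/6$. Multiply $E$ by a cutoff equal to $0$ for $u\le\rho/8$ and to $1$ for $u\geq\rho/6$. Then smooth $E/u$ in the variable $\log u$, using a kernel of width $\rho^c$ that reproduces polynomials of degree less than $k$. The resulting function $Y$ is supported in $[\rho/16,2\rho]$, and
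\[
\|E-Y\|_0\le C(\rho+\rho^{ck-A})\le C\rho,\qquad\|Y\|_j\le C_j\rho^{3/4-cj}.
\]
By Lemma~\ref{lem:cons} and the bound on $Q$, the moments of $Y$ are $O(\rho^{7/8})$. Replace $f$ by $f-\cR Y$. Proposition~\ref{prop:inverse} gives
\[
\|\cR Y\|_2\le C\rho^{23/32},\qquad\|\cR Y\|_k\le\rho^{-A-1}.
\]
By \eqref{eq:lin}, the new error satisfies $\|E\|_0\le C\rho^{7/8}$. It is supported in $[0,2\Lambda\rho]$.

\emph{Second phase: we move the error.} Perform compensation steps, starting just before the support of the error, until the error vanishes for $u\ge\tilde\rho:=\rho^{1+\beta}$. Call the result $\tilde f$. The number of steps is at most $C+\ell^{-1}\beta\log(1/\rho)$, and $\tilde f=f^*$ on $[0,\tilde\rho/4]$.

These steps change $f$, in the norm $\|\cdot\|_0$, by at most
\[
C\rho^{7/8-B\beta}=C\rho^{13/16+\beta}\le\tilde\rho^{\,3/4}.
\]
On $(0,4\Lambda\tilde\rho]$, this change is the only contribution to $\tilde f-f^*$. Moreover, throughout both phases,
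\[
\|f-f^*\|_0\le C\rho^{23/32},\qquad\|f-f^*\|_k\le C\rho^{-A-1-B\beta}\le\rho^{-A-2}=\tilde\rho^{\,-A}.
\]
By interpolation and the choice of $k$, it follows that
\begin{equation}\label{eq:C2}
\|f-f^*\|_2\le\rho^{5/8}.
\end{equation}
Inductively, this justifies the smallness assumption at each step.

\emph{Conclusion.} The arcs have changed only on $[\tilde\rho/4,4\Lambda\rho]$. On this interval, \eqref{eq:C2} gives $|(\tilde f-f^*)''|\le2\rho^{5/8}/s$. Since $(1+\beta)/2<5/8$, this is much smaller than $-(f^*_{g,i})''=\frac34i\eta s^{-1/2}$. So the arcs remain concave. By \eqref{eq:C2} they also remain ordered and $3\eta$-Lipschitz. Thus $\tilde f$ is prepared at scale $\tilde\rho$.

Finally, $\Delta=\tilde f-f$ has compact support in $(0,\infty)$ and $\psi^-M(-1)=0$, so $\cM\Delta$ does not contribute to $Q$. By \eqref{eq:lin} and \eqref{eq:C2}, the change in $Q$ is $O(\rho\cdot\rho^{1/2}\cdot\rho^{5/8})$. Continuity follows from the first estimate of Lemma~\ref{lem:graph} and from the smoothing.
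\end{proof}

\subsection{Convergence of the compensations near \texorpdfstring{$s=1$}{s=1}}

\begin{lem}\label{lem:start}
If $\rho$ is small enough, and then $\delta>0$ is small enough, there are families $f(p)$ prepared at scale $\rho$ and indexed by a compact interval. They depend continuously on $p$ for the uniform norm on $[0,\frac12]$, and $Q(f(p))$ takes both values $\pm\rho^{15/8}$.
\end{lem}

\begin{proof}
\emph{The case $\delta=0$.} Translating the lune at $g$ by a vector $(x_g,y_g)$ in the $(s,t)$-plane raises the line $t=i\eta s$ by $\varphi_{g,i}=y_g-i\eta x_g$. Every constant vector $\varphi$ arises uniquely in this way, and
\[
(M(-1)\varphi)_e=-\frac\eta{r_{e,1}r_{e,2}}\sum_{g\in e}\sgn(g)(x_g+a_ey_g).
\]
So $\ker M(-1)$ contains the tangent space of $\cC$. The two spaces are equal, since both have dimension $\frac{4N}3-(N-1)$. By Proposition~\ref{prop:symbol}(\ref{it:simple}), we can choose $\varphi$ in this kernel with $\psi^-M'(-1)\varphi=-1$.

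Let $f^p$ be obtained from $f^*$ by the translations $p(x_g,y_g)$, where $|p|\le2\rho^{15/8}$. Since $x_g+a_ey_g$ is the same at both ends of $e$, the family $f^p$ still solves the equations for $\delta=0$. Let $\lambda$ be smooth, equal to $0$ on $(-\infty,\frac14]$ and to $1$ on $[\frac12,\infty)$. Extending $h$ past $s=1$ by its formula, put
\[
f^0=f^*+\lambda(s/\rho)(f^p-f^*).
\]
Then $\|f^0-f^*\|_j\le C_j\rho^{7/8}$, the arcs are strictly concave, and the error is supported in $[\rho/6,2\rho/3]$.

The Mellin transform of $\lambda(\cdot/\rho)$, defined for $\Re\zeta<-1$, has a simple pole at $-1$ with residue $-1$. So the transform of $\cM(\lambda(\cdot/\rho)\varphi)$ equals $-M'(-1)\varphi$ at $\zeta=-1$. We also have $f^p-f^*=p\varphi+O(|p|\rho^{1/2})$ for $s$ of order $\rho$. With \eqref{eq:lin}, this gives
\begin{equation}\label{eq:Qp}
Q(f^0)=p\bigl(1+O(\rho^{1/2})\bigr).
\end{equation}

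\emph{A formal solution at the right corners.} Now fix $\rho$ and let $\delta>0$. We will modify $f^0$ by $O(\delta)$, and only for $s>2\rho/3$.

The vectors $(1,0)+p(x_g,y_g)$ define a tangent vector to $\cC$, by Lemma~\ref{lem:seed}(\ref{it:C}). So we can move the right corners by $O(\delta)$, continuously in $p$, to a configuration in $\cC$. Translate the coordinates $(s,t)$ and $(U,R)$ so that these corners are at $(1,0)$. For $s>2\rho/3$, the arcs and the maps \eqref{eq:UR} are now within $O(\delta)$ of $f^*$ and $(s+a_et,t)$, in every $C^j$ norm.

Let $n\geq k$ be an integer. Consider the map that sends the Taylor coefficients of the arcs at $s=1$, of orders $1,\dots,2n$, to those of the error at $u=1$. At $\delta=0$ and $f=f^*$, its derivative is block triangular. Since $h'(1)=-\frac12$, the diagonal blocks are $M(-j-1)$, $1\le j\le 2n$, with $\eta$ replaced by $-\eta/2$. They are surjective by Proposition~\ref{prop:symbol}(\ref{it:rank}).

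By the implicit function theorem, a further smooth modification of size $O(\delta)$, continuous in $p$, makes the error $O(\delta(1-u)^{2n+1})$. We still call this family $f^0$. As $1-u\sim2e^{\theta/2}$, the function $E(f^0)/h$ and its $\theta$-derivatives are $O(\delta e^{n\theta})$ on $\{u\geq3\rho/4\}$.

\emph{The compensation series.} For a large integer $m$, perform the steps at $j\ell$, for $j=-m,-m+1,\dots$, until they have passed $u=9\rho/10$ for every edge. Write the arcs as $f^0+hw$, and let $W_j$ be the $C^{k+1}$ norm of $w$, in the variable $\theta$, after the step at $j\ell$. By \eqref{eq:stepG} and Lemma~\ref{lem:graph},
\[
W_j\le C_*\bigl(W_{j-1}+C_n\delta e^{nj\ell}\bigr),
\]
and each step is $C_*$-Lipschitz in $C^0$. The constant $C_*$ can be taken independent of $n$, provided that $\delta$ is small in terms of $n$.

Choose $n$ with $e^{n\ell}\ge2C_*$. Then $W_j\le2C_*C_n\delta e^{nj\ell}$, uniformly in $m$, which also ensures the smallness needed in Lemma~\ref{lem:graph}. The procedures started at $-m-1$ and at $-m$ differ initially by $O(e^{-nm\ell})$. They differ at the end by $O(C_*^me^{-nm\ell})=O(2^{-m})$.

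So the final $w$ converges as $m\to\infty$, uniformly in $\theta$ and $p$. Since each step is local, the limit and its first $k$ derivatives are $O(\delta e^{n\theta})$. Hence $hw$ is $O(\delta)$ in the usual $C^k$ norm, up to and including $s=1$.

Return to the original coordinates. For small $\delta$, the limit family $f(p)$ is admissible, its error vanishes for $u\ge\rho$, and it is prepared at scale $\rho$. The value of $Q$ differs from \eqref{eq:Qp} by $O(\delta)$, and the lemma follows.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}
Fix $\rho_0$ small, then $\delta>0$ as in Lemma~\ref{lem:start}, and put $\rho_{j+1}=\rho_j^{1+\beta}$. We construct nested compact intervals $I_j$ and families $f_j(p)$, $p\in I_j$, continuous in $p$ and prepared at scale $\rho_j$, such that
\[
\{Q(f_j(p)):p\in I_j\}=\bigl[-\rho_j^{15/8},\rho_j^{15/8}\bigr].
\]
For $j=0$, restrict the families of Lemma~\ref{lem:start} to a suitable subinterval. Given $f_j$, define $f_{j+1}$ on $I_j$ by Lemma~\ref{lem:stage}. Since $\rho_j^{15/8}-C\rho_j^{17/8}>\rho_{j+1}^{15/8}$, the intermediate value theorem provides $I_{j+1}\subset I_j$.

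Take $p\in\bigcap_jI_j$. On each set $\{s\ge s_0\}$ with $s_0>0$, the sequence $f_j(p)$ is eventually constant. Its limit is an admissible family whose error vanishes identically. Lemma~\ref{lem:bodies} completes the proof.\qed

\appendix
\section{Proof of Proposition~\ref{prop:symbol}}\label{app}
We complexify $\cZ$ and multiply vectors coordinatewise. Set
\[
\lambda_e(\eta)=\log\frac{1+2\eta a_e}{1+\eta a_e},\qquad
\cV=\{b\in\C^N:\ X\in\cZ\text{ and }bX\in\cZ\text{ for some }X\neq0\}.
\]
A vector $\psi$ lies in the left kernel of $M(\zeta)$ if and only if $(\psi_er_{e,i}^\zeta)\in\cZ$ for $i=1,2$. So the vectors listed in (\ref{it:simple}) lie in the respective kernels, and the left kernel at $0$ is $\cZ$. Furthermore, the rank of $M(\zeta)$ is less than $N$ exactly when $e^{\zeta\lambda}\in\cV$.

The set $\cV$ is algebraic, and $\dim\cV\le N-3$. To see this, suppose that the support of $X$ has $l$ edges, $v$ vertices and $q$ components. It is planar and bipartite, with no vertex of degree one, so $l\le2v-4q$. Its cycle space thus has dimension $r=l-v+q\le(l-2)/2$. The corresponding $b$ depend on at most $(2r-1)+(N-l)\le N-3$ parameters.

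\subsubsection*{Analytic families of zeros}
We claim the following.
\begin{quote}
$(*)$ For any non-zero constants $c_e$, there are only countably many small $\eta$ such that $(c_ee^{\zeta\lambda_e(\eta)})\in\cV$ for some $\zeta\in\C\setminus\Q$.
\end{quote}
The pairs $(\eta,\zeta)$ satisfying this inclusion form a complex analytic set. It therefore suffices to show that $\zeta$ is a rational constant along any germ of curve $\zeta=\zeta(\eta)$ in this set.

We use Ax's theorem \cite{Ax}: if analytic germs $y_1,\dots,y_r$ in one variable are $\Q$-linearly independent modulo constants, then $\C(y_1,\dots,y_r,e^{y_1},\dots,e^{y_r})$ has transcendence degree at least $r+1$ over $\C$.

By \eqref{eq:generic}, the $\lambda_e$ have pairwise distinct singularities. They are therefore linearly independent modulo constants, and algebraically independent by Ax's theorem. The field $\C(\eta,\zeta,\lambda,e^{\zeta\lambda})$ has transcendence degree at most $2+N+(N-3)=2N-1$. By Ax's theorem again, the $2N$ functions $\lambda_e,\zeta\lambda_e$ satisfy two independent relations
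\[
\zeta L_j(\lambda)=L_j'(\lambda)+\kappa_j,\qquad j=1,2,
\]
where $L_j,L'_j$ are rational linear forms and $\kappa_j\in\C$. The forms $L_1,L_2$ are independent, since the $\lambda_e$ are. The identity $L_2(L_1'+\kappa_1)=L_1(L_2'+\kappa_2)$ then holds between polynomials. So $L_1$ divides $L_1'+\kappa_1$, and $\zeta$ is a rational constant. This proves $(*)$.

\subsubsection*{Rational values of $\zeta$}
Suppose that $b$ has distinct coordinates, that $X\neq0$, and that $X,bX\in\cZ$. At a vertex with edges $e,e',e''$, the vector $(X_e,X_{e'},X_{e''})$ is proportional to $(b_{e'}-b_{e''},\,b_{e''}-b_e,\,b_e-b_{e'})$. Since $\Gamma$ is connected, $X$ has no zero coordinate and is unique up to a factor. In particular, the left kernels at $\pm1$ have dimension one. Going around the square face of \eqref{eq:generic}, we also get
\[
W(b):=\prod_{j=1}^4\frac{b_{e_j}-b_{e_j'}}{b_{e_{j-1}}-b_{e_j'}}=1.
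\]
The function $W$ is unchanged when a M\"obius map is applied to all the coordinates. By Lemma~\ref{lem:cons}, $W(a)=1$.

Put $q_e=\eta a_e/(1+\eta a_e)$, so that $W(q)=1$ and $e^{\lambda}=1+q$. Up to a M\"obius map, the function $((1+q)^\zeta-1)/\zeta$ equals $q+\frac{1-\zeta^2}{12}q^3+O(q^4)$. Hence, locally uniformly in $\zeta\in\C$,
\begin{equation}\label{eq:W}
\log W\Bigl(\frac{e^{\zeta\lambda}-1}\zeta\Bigr)=\frac{1-\zeta^2}{12}\,\gamma\eta^2+O(\eta^3),
\end{equation}
where the argument is read as $\lambda$ if $\zeta=0$. Since $\gamma\ne0$, each rational $\zeta\notin\{0,\pm1\}$ satisfies $e^{\zeta\lambda}\in\cV$ for only countably many $\eta$. With $(*)$, this proves (\ref{it:rank}).

Now let $\psi$ be a holomorphic vector of the kind excluded in (\ref{it:simple}). If $\zeta_0=\pm1$, the vertex computation above, carried out modulo $(\zeta-\zeta_0)^2$, shows that the left-hand side of \eqref{eq:W} has a double zero at $\zeta_0$. If $\zeta_0=0$, differentiation gives $\lambda\psi(0)\in\cZ$, so $W(\lambda)=1$. Both conclusions contradict \eqref{eq:W} for small $\eta\ne0$. This proves (\ref{it:simple}).

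\subsubsection*{The lower bound}
A non-zero minor is an exponential polynomial with real exponents, so one of its terms dominates when $|\Re\zeta|$ is large. In view of (\ref{it:rank}), it is enough to prove (\ref{it:dio}) for large $|\Im\zeta|$ in each strip $|\Re\zeta|\le x_0$, $x_0\in\mathbb N$.

Divide row $e$ of $M$ by $r_{e,1}^\zeta$. The sum of the squared moduli of the maximal minors becomes $P(e^{\zeta\lambda})$, where $P\geq0$ is a real polynomial on $\C^N$ with zero set $\cV$. Write $\eta=\eta_0+\tau\xi$ and $\zeta=\mathrm i/\tau+z$, where $\tau$ is small, $|\xi|\le1$, $|\Re z|\le x_0$ and $|\Im z|\le1$. Then
\begin{equation}\label{eq:zoom}
e^{\zeta\lambda_e(\eta)}=c_e\exp\Bigl(\mathrm i\,\frac{\lambda_e(\eta_0+\tau\xi)-\lambda_e(\eta_0)}\tau+z\lambda_e(\eta_0+\tau\xi)\Bigr),\qquad|c_e|=1.
\end{equation}
Regard the $c_e$ as free parameters on the unit circle, and let $\eta_0$ range over a small compact interval. The right-hand side is then analytic on a compact set of parameters, which includes $\tau=0$. Let $S(c,\eta_0,\tau,\epsilon)$ be the set of $\xi\in[-1,1]$ for which $P$, evaluated at \eqref{eq:zoom}, is at most $\epsilon$ for some $z$.

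These sets form a globally subanalytic family. We use two standard properties of this o-minimal structure \cite{DM}. The number of connected components is bounded in any definable family. A positive definable function of $\tau>0$ is at least $\tau^C$ near $0$, for some $C$.

Fix $\tau\neq0$. As $\epsilon\to0$, the maximal length of an interval contained in some $S(c,\eta_0,\tau,\epsilon)$ tends to zero. Otherwise, by compactness, some $S(c,\eta_0,\tau,0)$ would contain an interval, contradicting $(*)$.

So the supremum of those $\epsilon\le1$ for which this length is at most $\tau^2$ is a positive definable function of $\tau$. By the two properties, there is $C$ such that $S(c,\eta_0,\tau,|\tau|^C)$ has measure $O(\tau^2)$, uniformly in $c$ and $\eta_0$.

Take $\tau=1/y$ with $y\in\mathbb Z$ and $|y|$ large, and cover the range of $\eta$ by intervals of length $|\tau|$. We find that the set of $\eta$ for which $P(e^{\zeta\lambda})\le|y|^{-C}$, for some $\zeta$ in the strip with $|\Im\zeta-y|\le1$, has measure $O(y^{-2})$. The Borel--Cantelli lemma gives (\ref{it:dio}).\qed

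\end{document}
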